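# Beliaev damping in the thermodynamic limit of the Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that density waves in the ground state of a three-dimensional Bose gas decay exponentially, at the rate predicted by Beliaev in 1958. The result concerns the full many-body Hamiltonian. The volume tends to infinity first and the density $\rho$ afterwards, with coupling $1/\rho$. The decay law holds for times $t=\rho\tau$ with $\tau$ in any bounded interval.

## 1. The result

Consider $N=\rho L^3$ bosons on $\mathbb T=\mathbb R^3/L\mathbb Z^3$ with Hamiltonian
$$H=-\sum_j\Delta_j+\rho^{-1}\sum_{i<j}v_L(x_i-x_j),$$
where $v_L$ is the periodization of $v$. Let $\Psi>0$ be the normalized ground state and $E_L$ its energy. Put
$$\omega(k)=\sqrt{k^4+2k^2\hat v(k)},\qquad S=k^2/\omega,\qquad A=1/S .$$

**Assumption.** The potential $v\not\equiv0$ is radial and nonnegative, $0\le\hat v\in C_c^\infty$, and $\omega''>0$ as a function of $|k|>0$.

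For example, take $v=\lambda|\check\psi|^2$ with $0\le\psi\in C_c^\infty$ radial and $\lambda$ small. Convexity is Beliaev's case: every phonon can decay, including the decay products.

For $k_1+k_2=k$, subscripts denote evaluation at $k_1$ and $k_2$. Put $\varpi=\omega_1+\omega_2-\omega$. The three-phonon vertex of Bogoliubov theory and its golden-rule rate are
$$\mathcal V=\tfrac12\sqrt{SS_1S_2}\,\big[\hat v_1(1+AA_2)+\hat v_2(1+AA_1)+\hat v(1-A_1A_2)\big],\qquad \gamma(k)=\frac\pi2\int\frac{d^3k_1}{(2\pi)^3}\mathcal V^2\delta(\varpi).\tag{1}$$

Fix $p\neq0$, $\nu>1$, and a real $\varphi\in C_c^\infty$ with $\int\varphi^2=(2\pi)^3$. Let $\varphi_\rho(k)=\rho^{3\nu/2}\varphi(\rho^\nu(k-p))$ and $n_k=\sum_je^{ik\cdot x_j}$. The density autocorrelation, averaged over a momentum window of width $\rho^{-\nu}$, is
$$C_{\rho,L}(t)=\frac1{L^3}\sum_{k\in(2\pi/L)\mathbb Z^3}\varphi_\rho(k)^2\,\frac1N\big\langle n_k\Psi,e^{-it(H-E_L)}n_k\Psi\big\rangle .$$

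**Theorem.** We have $\gamma(p)>0$. There is a real number $\sigma(p)$, given by (20) below, such that for every $\tau_0<\infty$
$$\lim_{\rho\to\infty}\ \limsup_{L\to\infty}\ \sup_{|\tau|\le\tau_0}\Big|e^{i\omega(p)\rho\tau}C_{\rho,L}(\rho\tau)-S(p)\,e^{-i\sigma(p)\tau-\gamma(p)|\tau|}\Big|=0 .$$

Equivalently, the phonon line of the dynamic structure factor is asymptotically Lorentzian, with centre $\omega(p)+\sigma(p)/\rho$ and half-width $\gamma(p)/\rho$. We do not treat the dilute limit or positive temperature.

### Previous results

Beliaev [1] predicted the damping. Dereziński, Li and Napiórkowski [2] and Dereziński and Pettinari [3] compute the rate and the energy shift in lowest-order perturbation theory. They do not control the many-body dynamics.

The rigorous results for the dynamics and spectrum in this scaling do not reach the phonon lifetime.

- Dereziński and Napiórkowski [4] obtain the Bogoliubov spectrum when $L^5\lesssim\rho$.
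- Petrat, Pickl and Soffer [5] obtain Bogoliubov dynamics for bounded times and volumes $\ll\rho^{1/3}$.
- With $L\to\infty$ first, Ferretti and Koskinen, and Ferretti [6], obtain Hartree dynamics for bounded times.
- Chen and Hott [7] extract the cubic collision term for times up to a power of $\log\rho$. Its effect on that scale tends to zero.

Damping on the kinetic time scale was proved for the lattice NLS by Lukkarinen and Spohn [8], and for lattice fermions by Madsen, Nam, Spohn and Tran [9]. Both results need dimension at least four and short kinetic times. The recently announced proofs of condensation and depletion in the thermodynamic limit [10] are static, and we do not use them.

To my knowledge, the theorem is the first derivation of a phonon lifetime from the many-body Hamiltonian of the Bose gas.

### Method

Following Chen and Hott, we use the density as the large parameter and obtain collisions from the cubic vertex at second order. Their Gronwall estimate limits both time and volume to powers of $\log\rho$.

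We approximate the ground state (§3–4) and centre the observables (§5) to an order that grows with $\rho$, uniformly in $L$. For this we use the collective variables of Bogoliubov and Zubarev [11] and non-Gaussian Wick polynomials, as in [12]. In §6, Mourre's differential inequality [13], applied to dilations *transverse to $p$*, shows that the decay products do not recombine.

## 2. Notation and basic estimates

Put
$$g=\rho^{-1/2},\qquad \Lambda=\lceil e^{\sqrt{\log\rho}}\rceil,\qquad T=e^\Lambda .$$
Thus $g\Lambda^C\to0$ and $\log^C\rho=o(\Lambda)$ for every $C$. The letter $\epsilon$ denotes any quantity that is $O(e^{-c\Lambda})$. Constants do not depend on $\rho$ or $L$. We take $\rho$ large and then $L\ge L_0(\rho)$, except that §2–3 hold for all $L\ge1$.

We write $\int dk$ for $L^{-3}\sum_k$, or for $(2\pi)^{-3}\int d^3k$ when $L=\infty$. Fourier multipliers are identified with their kernels, and $\tau_y$ is translation.

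Let $n=g^2\sum_j\delta_{x_j}=1+g\xi$. Write $\xi(f)=\int f\xi$, $\xi_k=\xi(e^{ik\cdot x})$ and $F'=\delta F/\delta\xi$. After adding the constant $\frac12L^3(v_L(0)-\rho\hat v(0))$, we have $H=-\Delta+\frac12\langle\xi,\hat v\xi\rangle$.

The chain rule gives $\nabla_jF=g\nabla F'(x_j)$. For a vector field $b_j=g\beta(x_j;\xi)$ it gives
$$\operatorname{div}b=\xi(\operatorname{div}\beta)+\int n\operatorname{tr}\beta,\qquad |b|^2=\int n|\beta|^2,\qquad \operatorname{tr}\beta(x):=\nabla_y\cdot\frac{\delta\beta(x)}{\delta\xi(y)}\Big|_{y=x}.\tag2$$

Define
$$u=\tfrac12(A-1),\qquad u_T=u(1-e^{-T\omega}),\qquad \omega_T=k^2(1+2u_T),\qquad P_t=e^{-t\omega_T}.$$
Then $\hat v=2k^2u(1+u)$. Also $\omega_T\asymp k^2+\min(|k|,Tk^2)$ and $|\partial^\alpha\omega_T|\lesssim|k|^{-|\alpha|}\omega_T$.

A multiplier with $|\partial^\alpha m|\le a_j2^{-j|\alpha|}$ on $|k|\sim2^j$, for $|\alpha|\le4$, has a kernel of $L^1$ norm at most $C\sum a_j$. Hence
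$$\sup_{t\geq0}\|P_t\|_1\le C,\quad \|\nabla P_t\|_1\le \frac C{\sqrt{t+t^2}}\ \ (t\le T),\quad \|\nabla u_T\|_1\le C\Lambda,\quad \|\omega-\omega_T\|_1\le \frac CT .\tag3$$
For the first bound, first subtract a smooth cutoff at the scale where $t\omega_T\sim1$.

Let $\|f\|_X=\sup_{t\ge0}\|P_tf\|_{W^{10,1}}$. This norm is equivalent to the $W^{10,1}$ norm and makes $P_t$ a contraction. The Leibniz rule, Sobolev embedding and (3) give
$$\begin{gathered}\|fh\|_X+\int\|f\tau_yh\|_Xdy+\int_0^T\|\nabla P_tf\cdot\nabla P_th\|_Xdt\le C\|f\|_X\|h\|_X,\\ \int_0^T\|\nabla P_tf\|_Xdt\le C\Lambda\|f\|_X.\end{gathered}\tag4$$
In the third term at most one factor carries eleven derivatives, so the singularity at $t=0$ is $t^{-1/2}$.

For a polynomial $F$, let $\|F\|_r$ be the infimum of $\sum r^m\prod_i\|f_i\|_X$ over its representations by monomials $\prod_{i=1}^m\xi(f_i)$. For translation-invariant polynomials and for covariant fields, use instead the monomials
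$$\int dy\prod_i\xi(\tau_yf_i)\qquad\text{and}\qquad\int dy\,f_0(x-y)\prod_i\xi(\tau_yf_i),$$
with the extra factor $\|f_0\|_X$ in the second case. By (4), covariant fields form a Banach algebra.

Invariant polynomials and fields also have Fourier symbols, which are functions of momenta ("legs") summing to zero. Their *symbol norm* is $\sum_mr^m\sup|\text{symbol}_m|\prod_i\langle k_i\rangle^{10}$.

Finally, put
$$\tilde u=10^{-2}\langle k\rangle^{-13},\qquad G=\sqrt{\omega(u+\tilde u)},\qquad\eta=G\xi.$$
The multiplier $G$ is positive, smooth as a function of $|k|$, and of order $-11/2$. Thus $G\in W^{5,1}$, $\nabla\tilde uG^{-1}\in W^{6,1}$ and $G^{-1}(1-\Delta)^{-3}\in L^1$. In particular,
$$|\xi(f)|\le C\|\eta\|_\infty\|f\|_{W^{6,1}},\qquad|\xi(f)|\le C\|\eta\|_1\|f\|_{W^{6,\infty}}.\tag5$$
By local Sobolev embedding, $|\nabla G|\le\Gamma$ for some $\Gamma$ with $\|\Gamma\|_X\le C$.

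## 3. An approximate ground state

We seek a wave function $e^{-U}$ with
$$U=\tfrac12\langle\xi,u_T\xi\rangle+Y,\qquad Y=\int_0^TZ(P_t\xi)\,dt .$$
Put $\beta_0=\nabla u_T\xi$, $\beta_Y=\nabla Y'$ and $\beta=\beta_0+\beta_Y$. Let $\Pi$ project onto degrees $2,\dots,\Lambda$. We solve
$$Z=\Pi\int\Big[(1+g\xi)(\operatorname{tr}\beta_Y-\beta_Y^2)-g\xi(\beta_0^2+2\beta_0\cdot\beta_Y)\Big].\tag6$$
Let $L^3e_L$ be the constant term of $\int\operatorname{tr}\beta$. Put $w_\lambda=1+\sum_i(|k_i|+\lambda)^{-1}$, summed over the legs carrying $\xi$.

**Lemma 1.** Hold $\Lambda$ fixed and regard $g$ as a complex parameter. There is $g_*=\Lambda^{-C}$ such that, for $|g|\le g_*$, equation (6) has a solution analytic in $g$ with the following properties.

1. Both of its norms are at most 1 for $r=\Lambda^{10}$.
2. Its part of degree $m$ vanishes to order $\max(1,m-2)$ at $g=0$.
3. For $L=\infty$, the gradients of its symbols are bounded by $\Lambda^Cw_0\prod\langle k_i\rangle^{-10}$.
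4. $|e_L-e_\infty|\le\Lambda^C/L$.

*Proof.* By (3) and (4),
$$\|\beta_0\|_r\le C\Lambda r,\qquad\|\beta_Y\|_r\le C\Lambda^2r^{-1}\|Z\|_r,\qquad\|\operatorname{tr}\beta_Y\|_r\le C\Lambda^2r^{-2}\|Z\|_r.$$
On symbols, the map $Z\mapsto Y$ is multiplication by $\iota=(1-e^{-T\Omega})/\Omega$, where $\Omega=\sum\omega_T(k_i)$. This factor satisfies
$$|k_i|\iota\le C,\qquad|k_i||k_j|\iota\le C\min(1,|k_i|,|k_j|).\tag7$$
Since $\langle\cdot\rangle^{-10}*\langle\cdot\rangle^{-10}\le C\langle\cdot\rangle^{-10}$, the three bounds above also hold in symbol norm.

So the right side of (6) preserves the unit ball in either norm and has Lipschitz constant at most $\Lambda^{-10}$. Picard iteration from zero gives property 1. Each iterate has property 2.

The symbol estimates persist if one input and the output are measured with the extra weight $w_{1/L}$, including the case $L=\infty$. Indeed, the weight of a differentiated leg $k_0$ is absorbed by
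$$|k_0|\iota\,(|k_0|+\lambda)^{-1}\le C(|k_1|+\lambda)^{-1},$$
and the weights of the two legs in a trace are summable. Hence the linearization of (6) is a contraction in this weighted norm.

The gradients of $k_0\iota$, $k_0\cdot k_1\iota$ and $ku_T$ are $O(\Lambda w_0)$, because $|\nabla\iota|\lesssim\iota^2(1+\max|k_i|)$. Differentiating the iterates therefore gives property 3.

Now restrict the $L=\infty$ solution to lattice momenta. It solves the lattice equation up to the Riemann-sum error in the traces. By property 3, this error has relative size
$$\Lambda^C\min(1,w_0/L)\lesssim\Lambda^Cw_{1/L}/L.$$
Contraction in the weighted norm gives property 4. ∎

By the Schwarz lemma, $Z$, $\beta_Y$ and
$$j:=(1+g\xi)\beta-\beta_0$$
are $O(g\Lambda^{C'})$ at any radius $r=\Lambda^C$. In $j$, the factor $\xi(x)$ is always integrated against a test function.

By (2), the local energy $e^UHe^{-U}$ is the polynomial
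$$\mathcal E(\xi)=\xi(\operatorname{div}\beta)+\int(1+g\xi)(\operatorname{tr}\beta-\beta^2)+\tfrac12\langle\xi,\hat v\xi\rangle.$$
Since $\xi(\omega_TY')=Z(\xi)-Z(P_T\xi)$, equation (6) gives
$$\mathcal E=L^3(e_L+\epsilon)+\langle\xi,m_T\xi\rangle+O\Big(g\Lambda^C\|P_T\eta\|_2^2+g\Lambda^C\Big|\int\xi\Big|\Big)\qquad\text{if }\|\eta\|_\infty\le\Lambda^3,\tag8$$
where $m_T=k^2(u-u_T)(1+u+u_T)\asymp\hat vP_T$.

The first error term is $Z(P_T\xi)$, estimated by placing two factors of each monomial in $L^2(dy)$. The second is the part of degree one. The degrees above $\Lambda$ contribute $\epsilon L^3$. Formula (8) holds for any real distribution $\xi$ satisfying the stated bound.

The operator $\mathcal L=-\Delta+2\nabla U\cdot\nabla$ acts by $\mathcal Le^{\xi(h)}=\mathsf a(\xi,h)e^{\xi(h)}$, where
$$\mathsf a(\xi,h)=\xi(\omega_Th)+2\int j\cdot\nabla h-\int(1+g\xi)(\nabla h)^2.\tag9$$

## 4. Comparison with the true ground state

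### Upper bound

**Lemma 2.** $E_L\le L^3(e_L+\epsilon)$.

*Proof.* First work on a torus of side $\ell\asymp\sqrt T$ with $\rho\ell^3\in\mathbb N$. Put
$$X_t=\Lambda^{-2}P_t\eta,\qquad \mathcal Y=\int_0^T\!\!\int t\,X_t(x)^{2\Lambda}\,dx\,dt .$$
For independent uniform particles, Bernstein's inequality bounds the mean of $X_t^{2\Lambda}$ by $(C/\Lambda)^{2\Lambda}$. Hence the set $\{\mathcal Y<1\}$ is nonempty.

The Lipschitz constant of $X_t(x)$ in $(t,x)$ is at most $e^{2\Lambda}$. If $|X_0(x)|>\Lambda$ somewhere, then $\mathcal Y\ge e^{-C\Lambda}(\Lambda/2)^{2\Lambda}>1$. So $\|\eta\|_\infty\le\Lambda^3$ on $\{\mathcal Y<1\}$.

As $\eta$ has mean zero, $\|P_T\eta\|_\infty\le\epsilon$. Thus (8) gives $\mathcal E=\ell^3(e_\ell+\epsilon)$ on this set.

We have $\|\nabla P_tG\|_{W^{6,1}}\le C/t$, and $\Gamma*n\le C$ on this set. So (9) gives
$$|\mathcal LX_t+\partial_tX_t|\le g\Lambda^C/t,\qquad\sum_j|\nabla_jX_t|^2\le C\Lambda^{-4}/t.$$
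Integrating by parts in $t$ and using Young's inequality, we get
$$\begin{aligned}\mathcal L\mathcal Y&\ge\iint\big[X_t^{2\Lambda}-g\Lambda^C|X_t|^{2\Lambda-1}-C\Lambda^{-2}X_t^{2\Lambda-2}\big]-T\!\int X_T^{2\Lambda}\\&\ge\frac{\mathcal Y}{2T}-T\ell^3(C/\Lambda)^{2\Lambda}\ \ge\ \frac{\mathcal Y-1}{2T}.\end{aligned}$$
The trial function $e^{-U}(1-\mathcal Y)_+$ now yields $E_\ell\le\ell^3(e_\ell+\epsilon)$.

To pass to large $L$, use the unshifted Hamiltonian and the standard periodic-to-Dirichlet construction. Choose $h$ supported in a cube of side $\ell+2$, with $\sum_{m\in\mathbb Z^3}h(x+m\ell)^2=1$ and $\int|\nabla h|^2\le C\ell^2$. Multiply the periodic ground state by $\prod_jh(x_j)$. The result is normalized and has density at most $\rho$. Since $v\ge0$, its energy exceeds the periodic energy by at most $C\rho\ell^2$.

Fill the large torus with disjoint copies of this state. Put the remaining $O(\rho L^3/\ell)$ particles in the constant state. The additional interactions cost $O(\rho L^3/\ell)$. Symmetrization is unnecessary, because the unrestricted ground state is bosonic. Property 4 of Lemma 1 finishes the proof. ∎

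### Lower bound

Let $\mathbb E$ and $\mathbb P$ refer to the translation-invariant measure $\Psi^2dx$. Let $[\,\cdot\,]_R$ denote truncation to $[-R,R]$. For $R\in[\Lambda,3\Lambda]$ and a large constant $C_1$, put
$$\eta^s=[\eta]_R,\qquad\eta^l=\eta-\eta^s,\qquad\eta^m=[\eta^l]_{C_1R},\qquad \xi^\bullet=G^{-1}\eta^\bullet,\qquad B=\{|\eta|>R\}.$$
Write $F^s=F(\xi^s)$. Define $\beta_1=-\nabla\tilde u\xi^m$ and $b_j=g(\beta^s+\beta_1)(x_j)$.

**Lemma 3.** For $R=3\Lambda$,
$$L^{-3}\mathbb E|\nabla\log\Psi+b|^2+\mathbb P(0\in B)+\mathbb E\big[|\eta^l(0)|+|v*\xi^l(0)|^2+|P_T\eta^s(0)|^2\big]\le\epsilon .$$

*Proof.* The field $b$ is Lipschitz in the particle positions. Integration by parts gives
$$E_L=\mathbb E|\nabla\log\Psi+b|^2+\mathbb E\big[\operatorname{div}b-|b|^2+\tfrac12\langle\xi,\hat v\xi\rangle\big].\tag{10}$$
We bound the last bracket pointwise. We have
$$\nabla_j\xi^s(f)=g\nabla f(x_j)-g\nabla G*(1_BG^{-1}f)(x_j),\qquad|\nabla_j\eta^m|\le g1_B\Gamma(x_j-\cdot).\tag{11}$$
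The terms containing $1_B$ contribute to $\operatorname{div}b$ at most
$$C\Lambda\int_B\Gamma*n\le C\Lambda(|B|+g\|\eta^l\|_1).$$
By (5), each of the terms
$$\xi^l(\operatorname{div}\beta_Y^s),\qquad g\xi^l\big(\operatorname{tr}\beta^s-(\beta^s+\beta_1)^2\big),\qquad g\xi^s(2\beta^s\cdot\beta_1+\beta_1^2),\qquad\int\beta_Y^s\cdot\beta_1$$
is $O(g\Lambda^C\|\eta^l\|_1)$.

What remains is $\mathcal E(\xi^s)$ plus a quadratic form. By (3), replacing $u_T$ by $u$ in that form costs $\epsilon\|\eta^l\|_1$. With the notation $\mu[a,b]=\langle\xi^a,\mu\xi^b\rangle$, the form is then
$$\begin{aligned}Q&=\tfrac12\hat v[l,l]+\omega u[s,l]+\omega\tilde u[s,m]+k^2\tilde u[l,m]-k^2\tilde u^2[m,m]\\
&=\int(\eta^s\eta^l+\eta^l\eta^m)-\omega\tilde u[s,l-m]+\Big\{\tfrac12\hat v[l,l]-u(\omega+2k^2\tilde u)[l,m]-k^2\tilde u^2[m,m]\Big\}.\end{aligned}$$
Use $\omega u\le\min(\hat v,G^2)$ and $\tilde u\le10^{-2}$, and complete the square in Fourier space. The braces are at least $\frac1{20}\hat v[l,l]-\|\eta^m\|_2^2$. Next,
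$$\eta^s\eta^l=R|\eta^l|,\qquad\eta^l\eta^m-(\eta^m)^2=C_1R|\eta^l-\eta^m|.$$
The kernel of $\omega\tilde uG^{-2}$ is a finite measure, so $|\omega\tilde u[s,l-m]|\le CR\|\eta^l-\eta^m\|_1$. For large $C_1$ we obtain
$$Q\ge R\|\eta^l\|_1+\tfrac1{20}\hat v[l,l].$$

Apply (8) to $\xi^s$, using $\int\xi^s=-\int\xi^l$ and $m_T\ge cG^2P_T^2-\epsilon G^2$. Put $\phi(R)=\mathbb E(|\eta(0)|-R)_+$. Then (10) and Lemma 2 give
$$L^{-3}\mathbb E\Big[|\nabla\log\Psi+b|^2+\tfrac1{20}\hat v[l,l]+c\|P_T\eta^s\|_2^2\Big]+\tfrac\Lambda2\phi(R)\le\epsilon+C\Lambda\,\mathbb P(|\eta(0)|>R).\tag{12}$$
In particular, $\phi\le\epsilon-C\phi'$ on $[\Lambda,3\Lambda]$. Hence $\phi(\Lambda)\le C$ and $\phi(2\Lambda)\le\epsilon$. Therefore $\mathbb P(|\eta(0)|>3\Lambda)\le\epsilon$, and (12) at $R=3\Lambda$ proves the lemma. ∎

### Transfer to the true generator

Fix $R=3\Lambda$. Let $\mathbf H=\Psi^{-1}(H-E_L)\Psi=\nabla^*\nabla$ on $L^2(\mathbb P)$.

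**Lemma 4.**

(a) Suppose $|F^s|+\|(F')^s\|_X\le1$, and let $w_j=gF^sf(x_j)$ for a vector field $f$. Up to an error $\epsilon\|f\|_X$ in $L^1(\mathbb P)$,
$$\nabla^*w=\Big[-F\xi(\operatorname{div}f)+\int(1+g\xi)f\cdot(2F\beta-\nabla F')\Big]^s .$$

(b) For each polynomial $F$ there is $\tilde F\in\operatorname{Dom}\mathbf H$ with
$$\|\tilde F-F^s\|_2+\|\mathbf H\tilde F-(\mathcal LF)^s\|_2\le\epsilon\|F\|_{\Lambda^2}.$$

(c) $\|\xi^l(f)\|_2\le\epsilon\|f\|_X$.

*Proof.* (a) Write $\nabla^*w=-\operatorname{div}w+2w\cdot b-2w\cdot(\nabla\log\Psi+b)$. By Cauchy–Schwarz and translation invariance, the last term has $L^1$ norm at most
$$2\|f\|_1\big(L^{-3}\mathbb E|\nabla\log\Psi+b|^2\big)^{1/2}.$$
Expand the other two terms using (2) and (11). Every term not displayed in (a) contains $\eta^l$, $\eta^m$ or $1_B\,\Gamma*n$, convolved with an integrable kernel and integrated against derivatives of $f$. Its other factors are bounded by $\Lambda^C$. Translation invariance and Lemma 3 bound its mean absolute value by $\epsilon\|f\|_X$.

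(b) Normalize $\|F\|_{\Lambda^2}=1$, and put $w_j=g\nabla(F')^s(x_j)$. Apply (11) and (a) to each monomial. They give $\|\nabla F^s-w\|_2\le\epsilon$ and $\|\nabla^*w-(\mathcal LF)^s\|_1\le\epsilon$.

Set $\tilde F=(\mathbf H+1)^{-1}(\mathcal LF+F)^s$. The Markov resolvent $(\mathbf H+1)^{-1}$ is a contraction on $L^1$ and on $L^\infty$, and $(\mathbf H+1)^{-1}\nabla^*$ is bounded on $L^2$. Hence $\|\tilde F-F^s\|_1\le\epsilon$ and $\|\tilde F-F^s\|_\infty\le\Lambda^C$. Interpolation gives the first estimate. The second follows from $\mathbf H\tilde F-(\mathcal LF)^s=F^s-\tilde F$.

(c) Let $\|f\|_X=1$. Since $v\ge0$ and $v(0)>0$, we have $|f|\le\Gamma_f*v$ for some $\Gamma_f\geq0$ with $\|\Gamma_f\|_1\le C$. Positivity of $n$ gives
$$|\xi^l(f)|\le C/g+I,\qquad I=\int\Gamma_f|v*\xi^l|.$$
Therefore $|\xi^l(f)|^2\le Cg^{-1}|\xi^l(f)|+4I^2$. Apply Lemma 3. ∎

## 5. Centring

For a function $K$ on $X$, put $\mathbb E_{K,h}F=e^{-K(h)}F(\partial_h)e^{K(h)}$ and $\mathbb E_K=\mathbb E_{K,0}$. On a monomial, $\mathbb E_{K,h}$ is the sum over set partitions of products of derivatives of $K$.

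**Lemma 5.** After decreasing $g_*=\Lambda^{-C}$, there is a translation-invariant polynomial $K=\sum_{m=2}^\Lambda K_m$, analytic in $|g|\le g_*$, with the following properties.

1. Its symbols satisfy $|\kappa_m|\le C|g/g_*|^{m-2}\min(1,|k_1|,\dots,|k_m|)$.
2. At $g=0$ it equals $\frac12\int hS_Th$, where $S_T=k^2(1-P_{2T})/\omega_T=S+\epsilon$.
3. At $g=\rho^{-1/2}$, we have $|\mathbb EF^s-\mathbb E_KF|\le\epsilon\|F\|_{\Lambda^4}$ whenever $\deg F\le\Lambda^2$.

*Proof.* Consider the map
$$\Phi(K)(h)=\Pi\int_0^T\mathbb E_{K,P_th}\Big[\int(1+g\xi)(\nabla P_th)^2-2\int j\cdot\nabla P_th\Big]dt .$$
We use two norms. The first is the supremum over $\|h\|_X\le r_0:=c/\Lambda$. The second is $\sum_m\sup|\kappa_m|/\min(1,|k_1|,\dots,|k_m|)$.

Each derivative of $K$ costs a factor $\Lambda^C$, by Cauchy's estimate for polynomials of degree at most $\Lambda$. A monomial of degree $m$ has at most $m^m$ partitions. The degree-$m$ part of $j$ has size $(|g|\Lambda^C)^{\max(1,m-1)}$. By (4), $\Phi-\Phi|_{g=0}$ therefore has size and Lipschitz constant $O(|g|\Lambda^C)$ on bounded sets of the first norm.

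The same holds in the second norm. All but one of the $\xi$-legs of $j$ decay like $\langle q\rangle^{-10}$, and the remaining leg is fixed by momentum conservation in its block. External legs coming from $K$ inherit the minimum. Legs coming from $\nabla h$ obtain it from (7), since there are at least two external legs.

Picard iteration gives a common fixed point $K$. In each iterate the degree-$m$ part vanishes to order $m-2$ in $g$. The Schwarz lemma gives property 1, and property 2 is immediate.

Now let $K^*(h)=\log\mathbb Ee^{\xi^s(h)}$. It is analytic and bounded by 1 for $\|h\|_X\le4r_0$. By Lemma 3, its linear part and $K^*(P_Th)$ are $O(\epsilon)$. In particular, $K^*-\Pi K^*=O(\epsilon)$ for $\|h\|_X\le2r_0$.

Apply Lemma 4(a) with $F=e^{\xi(P_th)}$ and $f=\nabla P_th$. Use $\mathbb E\nabla^*w=0$ and integrate over $t\in[0,T]$. The first term of (9) integrates to $K^*(h)-K^*(P_Th)$, and by (4) the errors integrate to $\epsilon$. Thus
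$$\Pi K^*=\Phi(\Pi K^*)+O(\epsilon).$$
By contraction, $K^*=K+O(\epsilon)$ for $\|h\|_X\le r_0$. Cauchy's estimate for $e^{K^*}-e^K$ gives property 3. ∎

Define the Wick map $J=e^{-K(\partial)}$, so that $Je^{\xi(h)}=e^{\xi(h)-K(h)}$. It fixes linear polynomials.

### The Fock norm

Let $k_*$ be a large constant, chosen in §6. Put $s=\max(S,g^4)$ for $|k|\le k_*$ and $s=\langle k\rangle^4$ otherwise. Then $\int dk/s\le C$. For a polynomial with symmetric Fourier kernels $F_m$, set
$$\|F\|^2=\sum_m m!\int|F_m|^2\prod_is(k_i)\,dk_i .$$
In this Fock space, $\xi_k=\sqrt s\,a_k^*$, and the corresponding derivative is $\partial_k=a_k/\sqrt s$. Let $H_0=\int\omega\,a_k^*a_k\,dk$.

A vertex of type $(a,b)$ is an operator $\int l(q;k)\,\xi_{q_1}\cdots\xi_{q_a}\partial_{k_1}\cdots\partial_{k_b}$, integrated over $\sum q=\sum k$. Suppose that $a,b\ge1$ and that its kernel in terms of $a^*,a$ is bounded by $\alpha(q)\alpha'(k)$. Put $[\alpha]^2=\sup_P\int_{\sum q=P}\alpha^2$. Cauchy–Schwarz bounds the norm of the vertex by
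$$\begin{aligned}&\Lambda^{a+b}[\alpha][\alpha']&&\text{between states of degree}\le\Lambda^2,\\ &E^{(a+b)/2}\Big[\frac{\alpha}{\prod\sqrt\omega}\Big]\Big[\frac{\alpha'}{\prod\sqrt\omega}\Big]&&\text{between states with }H_0\le E.\end{aligned}\tag{13}$$

The quantity $\mathbb E_K[\overline{JF}\,JF_1]$ is obtained by applying $\exp\big(K(\partial+\partial')-K(\partial)-K(\partial')\big)$ to $\bar F\otimes F_1$ at zero. The two-point pairing is bounded in modulus by $s(1+g\Lambda^C)$.

Every other term in the exponent is a vertex with $a,b\ge1$. By Lemma 5 and (13), the norms of these vertices sum to $O(g\Lambda^C)$; to see this, use the minimum in property 1 to cancel one factor $s^{-1/2}$ on each side. The first bound in (13) is multiplicative under normal-ordered products.

Hence, for degree at most $\Lambda^2$ and $O:=\int\varphi_\rho(k)\xi_k\,dk$,
$$\mathbb E_K|JF|^2\le2\|F\|^2,\qquad\big|\mathbb E_K[\bar O\,JF]-\langle O,F\rangle\big|\le g\Lambda^C\|F\|.\tag{14}$$

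### The centred generator

The operator $\mathsf L=J^{-1}\mathcal LJ$ has normal symbol $\mathbb E_{K,h}\,\mathsf a(\xi+\zeta,h)$. Here $\zeta$ marks created legs and $h$ marks annihilated legs.

Consider first the part with no created leg. It vanishes in degrees 0 and 1. In degrees $2,\dots,\Lambda$, the equation $K=\Phi(K)$ shows that it is $-e^{-T\Omega}$ times the $t=0$ integrand of $\Phi$. That integrand contains $\nabla h$, so these symbols are $O(\Lambda^C/T)$.

For the other vertices, when $|g|\le g_*$ and $|k_i|\le k_*$, the estimates in Lemma 5 give
$$|l|\le\Lambda^{C(a+b)}\Big(\sum|k_i|\Big)\prod\langle q_i\rangle^{-10}.$$
Such a vertex vanishes to order $a+b-2$ in $g$, and it has parity $(-1)^{a+b}$ in $g$.

Call a polynomial $\chi$ *moderate* if its degree is at most $\log^C\rho$, its momenta are at most $k_*$, and both its kernels and $\|\chi\|_{\Lambda^4}$ are bounded by $\exp(\log^C\rho)$. The Schwarz lemma and (13) give, for moderate $\chi$,
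$$\|(\mathsf L-H_0-gV-g^2W)\chi\|\le g^3\Lambda^C\|\chi\|+\epsilon,\tag{15}$$
where $V$ and $W$ are the Taylor coefficients of $\mathsf L$.

**The cubic vertex.** We have $V=V_++V_-$, of types $(2,1)$ and $(1,2)$:
$$V_+\xi_k=\int c(k_1,k_2)\,\xi_{k_1}\xi_{k_2}\,dk_1,\qquad V_-(\xi_{k_1}\xi_{k_2})=d\,\xi_k .$$
Put $k_3=-k$. First order in (6) and (9) gives, for $T=\infty$,
$$\begin{gathered}y=\frac{2\sum_{i<j}k_i\cdot k_j\,u_iu_j}{\omega_1+\omega_2+\omega_3},\qquad c=k\cdot(k_1u_1+k_2u_2)+k^2y,\\ d=2k_1\cdot k_2+2c(k,-k_2)S_2+2c(k,-k_1)S_1 .\end{gathered}$$
For finite $T$, replace $u$, $S$ and $1/\sum\omega_i$ by $u_T$, $S_T$ and $\iota$. This changes the symbols by $\epsilon$ when all legs exceed $g^3$. In both cases $|c|\le C|k|$ and $|d|\le C|k_1||k_2|$.

Since $2c=k\cdot k_1A_1+k\cdot k_2A_2-k^2(1-2y)$, substitution gives
$$A_1A_2\,d-2Ac=-\varpi(1-2y).\tag{16}$$

**The second-order term.** Write $j=gj_2+g^2(j_1+j_3)+\dots$, with subscripts denoting degree, and let $\dot K=\partial_gK|_{g=0}$. The symbol of $W$ is
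$$2\int\nabla h\cdot\Big[j_1(\zeta)+2j_2(\zeta,\dot K'(h))+\mathbb E_{K|_{g=0},h}\big(j_3(\xi+\zeta)-j_3(\xi)\big)\Big].$$
We need four facts about it.

- Its vertices have two or four legs, and real symbols bounded by $C\sum|k_i|$ on bounded sets. No factor $\Lambda$ occurs, since only finitely many symbol operations of bounded degree are involved.
- For $L=\infty$, the gradients of its symbols are $O(\Lambda^Cw_0)$ on bounded sets. This follows from Lemma 1, because the symbol of $\dot K$ is Lipschitz and $O(\min|k_i|)$.
- Its $(1,1)$ symbol converges locally uniformly on $k\ne0$ to a continuous real function $\mathsf w(k)$ as $L\to\infty$ and then $T\to\infty$. This is dominated convergence in a single loop integral.
- Since $\hat v$ has compact support, for each $E$ there is $E^+\geq E$ such that $V$ and $W$ map $\{H_0\le E\}$ into $\{H_0\le E^+\}$.

## 6. The phonon resolvent

In this section $L=\infty$. Put $E_1=\omega(p)+1$, $E_2=E_1^+$ and $E_3=E_2^+$. Let $\Theta$ be smooth, equal to 1 on $[0,E_3]$ and to 0 above $2E_3$. Choose $k_*$ with $\omega(k_*)>(3E_3)^+$.

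Cut off smoothly the legs below $g^3$ in $V$, using the $T=\infty$ formulas. Cut off smoothly the legs below $g^{1/4}$ in $W$. Multiply both operators on each side by $\Theta(H_0)$. Call the results $\tilde V$ and $\tilde W$, and put
$$\mathsf H=H_0+g\tilde V+g^2\tilde W.$$

This operator preserves the total momentum $p'$. On the fibre $p'$, let $\perp$ denote projection orthogonal to $p'$, and put
$$M=\sum_i\omega'(|k_i|)\frac{|k_i^\perp|^2}{|k_i|}\ \ge0 .$$
The Cauchy–Schwarz estimates below hold on each fibre.

**Dissipativity.** By the second bound in (13), $\tilde V$ and $\tilde W$ are bounded, uniformly in $\rho$ and in the number of phonons. By (16) and $|y|\le C/|k_1|$, we have $\tilde V-\tilde V^*=[H_0,\mathsf B]$ with $\mathsf B$ uniformly bounded. Also, for $\theta\ge0$,
$$\|(H_0-\operatorname{Re}z)\chi\|\le\|(\mathsf H-i\theta M-z)\chi\|+Cg\|\chi\|.$$
Taking imaginary parts therefore gives
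$$(\operatorname{Im}z-C_0g^2)\|\chi\|^2+\theta\|M^{1/2}\chi\|^2\le(1+Cg)\|\chi\|\,\|(\mathsf H-i\theta M-z)\chi\|.\tag{17}$$
The adjoint obeys the same bound. From now on,
$$z=\omega(p)+g^2z_0,\qquad z_0\text{ fixed},\quad\operatorname{Im}z_0\ge2C_0 .$$

**Smoothing.** If $\mathsf X$ is $\tilde V_-$ or $\tilde V_+^*$, and $\operatorname{Im}z'\ge g^2$, then
$$\|\mathsf X|H_0-z'|^{-1/2}\|^2+\|\mathsf X(M+g^2)^{-1/2}\|^2\le C\log\rho.\tag{18}$$
Indeed, the kernel of $\mathsf X$ is $O(\sqrt{\omega\omega_1\omega_2})$. Apply Cauchy–Schwarz in $k_1$, holding $k$ and the spectator momenta fixed, as in (13). It remains to bound
$$\int_{|k_1|\le k_*}\frac{dk_1}{|\omega_1+\omega_2-x|+g^2}\qquad\text{and}\qquad\int_{|k_1|\le k_*}\frac{dk_1}{|k_1^\perp|^2+g^2}$$
by $C\log\rho$, uniformly in $k$ and $x$. The second bound is immediate. For the first, use the coordinates $r_i=|k_i|$. The measure is $Cr_1r_2\,dr_1dr_2/|k|$ on $|r_1-r_2|\le|k|$, and $\omega'\ge\omega'(0)>0$. Integrating first in $r_1+r_2$ gives the bound.

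**Lemma 6.** $g^2\langle O,(\mathsf H-z)^{-1}O\rangle\to S(p)/(\sigma(p)-i\gamma(p)-z_0)$.

*Proof.* Fix $p'\in\operatorname{supp}\varphi_\rho$; all estimates are uniform in $p'$. Let $e$ be the unit one-phonon vector of this fibre, and let $\mathcal R_\theta=(\mathsf H-i\theta M-z)^{-1}$ for $0\le\theta\le1$. Put
$$\chi=g^2\mathcal R_\theta e,\qquad\tilde\chi=g^2\mathcal R_\theta^*e,\qquad f(\theta)=\langle e,\chi\rangle .$$
By (17), $\|\chi\|\le C$ and $\|M^{1/2}\chi\|\le Cg\theta^{-1/2}$. The same bounds hold for $\tilde\chi$.

*Step 1: absorbing the decay products does not change $f$.* The dilations $k^\perp\mapsto e^\lambda k^\perp$ act unitarily on the fibre and fix $e$. Let a dot denote the derivative of a conjugated operator at $\lambda=0$.

Then $\dot H_0=M$, and $|\dot M|\le CM$ at bounded energy. The explicit formulas show that the kernels of $\dot{\tilde V}$ obey the same bounds as those of $\tilde V$, so (18) applies to them. The gradient bound on $W$ gives $\|\dot{\tilde W}\|\le\Lambda^Cg^{-1/4}$.

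Since $f(\theta)$ is unchanged by conjugation,
$$\big\langle\tilde\chi,(M+g\dot{\tilde V}+g^2\dot{\tilde W}-i\theta\dot M)\chi\big\rangle=0 .$$
On the other hand, $f'(\theta)=ig^{-2}\langle\tilde\chi,M\chi\rangle$. Consequently
$$|f'(\theta)|\le C\theta^{-1/2}\log\rho+\Lambda^Cg^{-1/4}.$$
Thus $f(0)=f(g^{1/2})+o(1)$.

*Step 2: evaluation at $\theta=g^{1/2}$.* On the two-phonon space, $H_0-i\theta M-z$ is multiplication by a function $D$. Put $\mu=\min(|k_1|,|k_2|)$. We claim that $|\varpi|+M\ge c\mu$ on bounded sets.

The function $M$ vanishes only on the axis through $p'$. By strict convexity, $\varpi$ vanishes on that axis only where $\mu=0$. Near $k_1=0$,
$$\varpi=\omega'(0)|k_1|-\omega'(|p'|)k_1^\parallel+O(k_1^2),\qquad\omega'(0)<\omega'(|p'|),$$
and similarly near $k_2=0$. This proves the claim.

Since $|\omega(p')-\operatorname{Re}z|\le C\operatorname{Im}z$, we get $|D|\ge c\theta\mu$. Hence $\|\tilde V_-D^{-1}\|\le C/\theta$ on the two-phonon space.

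Write $\chi_m$ for the $m$-phonon component. By (18), the two-phonon equation reads
$$D\chi_2=-g\tilde V_+\chi_1+O(g^2\theta^{-1/2}\log\rho).$$
Therefore
$$g\tilde V_-\chi_2=-g^2\tilde V_-D^{-1}\tilde V_+\chi_1+O(g^{9/4}\log\rho).$$

The contribution of $\chi_3$ to $(\tilde W\chi)_1$ is $o(1)$. Indeed, $\|1_{M\ge g}\chi\|\le Cg^{1/4}$, while the $L^2$ norm of the $(1,3)$ kernel on $\{M<g\}$ tends to zero.

As $\omega(p')-\omega(p)=o(g^2)$, the one-phonon equation becomes
$$\big(\mathsf w(p)-z_0-\tilde V_-D^{-1}\tilde V_+\big)f(\theta)=1+o(1).\tag{19}$$

Here $\tilde V_-D^{-1}\tilde V_+$ is the integral of $cd/D$ times cutoffs. The numerator is $O(\mu)$ and has bounded gradient. Near $k_1=p/2$, the function $D$ stays away from zero. Elsewhere $|\nabla\varpi|$ is bounded below, and we integrate by parts using
$$\frac1D=\frac{\nabla\varpi\cdot\nabla\log D}{\nabla\varpi\cdot\nabla D}.$$
The second derivatives of $\varpi$ and $D$ are $O(1/\mu)$, and $\log D\to\log(\varpi-i0)$ in $L^1_{\rm loc}$. So the integral converges. By (19), $f(0)\to(\Sigma-z_0)^{-1}$, where
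$$\Sigma=\mathsf w(p)-\int\frac{cd}{\varpi-i0}\,dk_1,\qquad\sigma(p):=\operatorname{Re}\Sigma.\tag{20}$$

*Step 3: identification of the rate.* Put
$$\mathfrak h=k\cdot k_1(AA_1-1)+k\cdot k_2(AA_2-1)+k_1\cdot k_2(A_1A_2+1).$$
On $\varpi=0$ the denominator of $y$ is $2Ak^2$, and substitution gives $4Ac=\mathfrak h$. Using $2\hat v=k^2(A^2-1)$, the square bracket in (1) equals
$$\mathfrak h+\tfrac12\varpi(A_1+A_2-A+AA_1A_2).$$
Together with (16), this gives $cd=\mathcal V^2/2$ on $\varpi=0$. Hence $\operatorname{Im}\Sigma=-\gamma(p)$.

As $k_1\to0$ along this surface,
$$\mathfrak h\to2A|p|\,\omega'(0)^2/\omega'(|p|)+2\hat v(p)>0,$$
so $\gamma(p)>0$. Finally, integrate over $p'$ and use $\|O\|^2\to S(p)$. ∎

**Lemma 7.** There is a polynomial $\chi$ with smooth kernels, moderate on every large torus, such that
$$\|\chi-(\mathsf H-z)^{-1}O\|\le\rho^{-10},\qquad\|(H_0+gV+g^2W-z)\chi-O\|=o(1).$$

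*Proof.* Let $z'=\operatorname{Re}z+ig^2\log^2\rho$. By (18),
$$\big\||H_0-z'|^{-1/2}(g\tilde V+g^2\tilde W)|H_0-z'|^{-1/2}\big\|\le\tfrac12 .$$
So the Born series for $(\mathsf H-z')^{-1}$ converges geometrically. By (17), the series
$$(\mathsf H-z)^{-1}=\sum_{m\ge0}(z-z')^m(\mathsf H-z')^{-m-1}$$
converges with ratio at most $1-c/\log^2\rho$.

Truncate both series after $\lceil\log^4\rho\rceil$ terms and apply the result to $O$. The error is smaller than every power of $\rho$. The result has degree $O(\log^8\rho)$ and is supported in $H_0\le2E_3$.

Each of the operators $(H_0-z')^{-1}$, $\tilde V$ and $\tilde W$ multiplies the supremum and Lipschitz norms of the kernels by at most $\rho^C$. These norms are therefore at most $\exp(C\log^9\rho)$.

Mollify each momentum variable at scale $\lambda=\exp(-\log^{10}\rho)$, and call the result $\chi$. The first estimate holds. Moreover, $\chi$ is an integral of monomials whose factors have $X$-norm at most $C\lambda^{-3}$. Hence it is moderate.

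It remains to remove the cutoffs. We have $\|\chi\|\le Cg^{-2}$. By (13), removing the small-momentum cutoffs costs
$$\Lambda^C(g\cdot g^{3/2}+g^2\cdot g^{1/8})\|\chi\|=o(1).$$
The resolvent equation gives first $\|1_{H_0>E_1}\chi\|\le C/g$, and then $\|1_{H_0>E_2}\chi\|\le C$. The cutoffs $\Theta$ have no effect on the part of $\chi$ below $E_2$. Removing them therefore costs $O(g\Lambda^C)$. ∎

## 7. Proof of the theorem

Restrict the kernels of $\chi$ to the momentum lattice. At fixed $\rho$, the Fock norms in Lemma 7 are limits of the corresponding Riemann sums. So for $L\ge L_0(\rho)$, (15) gives
$$\|(\mathsf L-z)\chi-O\|=o(1).$$

Let $F=J\chi$. Then $(\mathcal L-z)F-O=J\big((\mathsf L-z)\chi-O\big)$. Both $\|F\|_{\Lambda^4}$ and $\|\mathcal LF\|_{\Lambda^4}$ are $e^{o(\Lambda)}$, so the errors in Lemmas 4 and 5 remain $O(\epsilon)$. Those lemmas and (14) give $\tilde F\in\operatorname{Dom}\mathbf H$ with
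$$\|(\mathbf H-z)\tilde F-O\|_{L^2(\mathbb P)}=o(1),\qquad g^2\mathbb E[\bar O\tilde F]=g^2\langle O,\chi\rangle+o(1).$$
They also give $\mathbb E|O|^2\to S(p)$.

Since $\mathbf H$ is self-adjoint, $\|(\mathbf H-z)^{-1}\|\le Cg^{-2}$. Lemmas 6 and 7 now imply
$$g^2\,\mathbb E\big[\bar O\,(\mathbf H-z)^{-1}O\big]\longrightarrow\frac{S(p)}{\sigma(p)-i\gamma(p)-z_0}\qquad(\operatorname{Im}z_0\ge2C_0).$$

The left side is the Stieltjes transform of the spectral measure of $\rho(\mathbf H-\omega(p))$ in the vector $O$. By translation invariance, the Fourier transform of this measure is $e^{i\omega(p)\rho\tau}C_{\rho,L}(\rho\tau)$.

Take any sequence $\rho\to\infty$ with $L$ growing sufficiently fast. A Stieltjes transform is determined by its values on a countable dense subset of a half-plane. So every vague limit of these measures is
$$\frac{S(p)}\pi\,\frac{\gamma(p)\,dx}{(x-\sigma(p))^2+\gamma(p)^2}.$$
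The total masses converge to $S(p)$, so the convergence is weak. The Fourier transforms therefore converge uniformly on bounded intervals, which is the theorem. ∎
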